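\documentclass[12pt]{article}
\usepackage[british]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\1}{\mathds{1}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Critical density of the stochastic sandpile model \\ with large toppling threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the abelian stochastic sandpile model on $\Z^d$, in which a site holding at least $k$ particles sends $k$ of them to independent random neighbours. We determine its critical density asymptotically as $k\to\infty$, in every dimension. It equals $(\frac12+\frac{\xi_d}{4d}+o(1))k$, where $\xi_d$ is the looping constant of loop-erased random walk. The coefficient of $k$ is $3/4$ on the line and $21/32$ in the plane. It is the stationary density of the deterministic sandpile with continuous heights, so a vanishing amount of noise restores the density conjecture for that model. The proof shows that the numbers of jumps out of the sites are nearly equidistributed modulo $k$, and combines this with the burning test.
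\end{abstract}

\section{Introduction}\label{intro}

We determine the critical density of the abelian stochastic sandpile model on $\Z^d$ to leading order in the toppling threshold. In this model a site with at least $k$ particles \emph{topples} at rate $1$, and $k$ of its particles then take independent simple random walk steps. Activity dies out locally at low densities and persists at high densities. Rigorous work on the critical density $\zeta_c(k)$ separating the two regimes has concentrated on $k=2$, where it is known to lie strictly between $0$ and $1$. To our knowledge its value was not known for symmetric jumps in any dimension, either for a particular $k\ge2$ or asymptotically. We prove that $\zeta_c(k)/k$ converges for every $d\ge1$, and that the limit is the stationary density of the deterministic sandpile, suitably normalized. In particular,
\[
\zeta_c(k)\sim\tfrac34\,k \ \text{ on } \Z \qquad\text{and}\qquad \zeta_c(k)\sim\tfrac{21}{32}\,k \ \text{ on } \Z^2 .
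\]
The same constant governs all ergodic initial distributions that are not already stable, as well as the stationary state of the driven system.

In \S\ref{background} we recall the density conjecture and earlier results. The theorems are stated in \S\ref{model} and the proof is outlined in \S\ref{method}. In \S\ref{sitewise} we set up the site-wise representation. In \S\ref{flat} we state the main estimate, which gives the density left behind by a stabilization with many topplings, and we derive the theorems from it: fixation in \S\ref{fixation} and activity in \S\S\ref{green}--\ref{activity}. The main estimate is proved in \S\ref{estimate}.

\subsection{Background}\label{background}

Bak, Tang and Wiesenfeld~\cite{BTW} introduced the \emph{deterministic sandpile} as a model of self-organized criticality. There a site with at least $2d$ particles sends one to each neighbour. Manna~\cite{Manna} proposed sending particles in random directions, and an abelian form of his model was studied by Dhar~\cite{Dhar99}. Either rule can be run in two ways. In the \emph{driven-dissipative} version, particles are added to a finite box and lost at its boundary, and the system settles at a stationary density. In the \emph{fixed-energy} version, particles are conserved and there is a phase transition at a critical density. The \emph{density conjecture}~\cite{DMVZ} explains self-organized criticality by asserting that these two densities agree.

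For the deterministic sandpile the stationary density is well understood. The stationary state is uniform on the recurrent configurations, which are in bijection with spanning trees~\cite{Dhar90,MD}. Levine and Peres~\cite{LP} showed that its density converges to
\begin{equation}\label{zeta_s}
\zeta_s=d+\frac{\xi_d-1}{2},
\end{equation}
where the \emph{looping constant} $\xi_d$ is the expected number of neighbours of the origin on the infinite loop-erased random walk from the origin. In the plane $\xi_2=\frac54$ and $\zeta_s=\frac{17}{8}$~\cite{PPR,KW}. On the line a recurrent configuration has at most one empty site, so \eqref{zeta_s} holds with $\xi_1=1$.

Fey, Levine and Wilson~\cite{FLW} disproved the density conjecture for the deterministic sandpile on several graphs. On $\Z^2$, their simulations put the critical density for Poisson initial states at $2.125288$ rather than $\frac{17}8$. The discrepancy is attributed to the memory that deterministic topplings keep of the initial state, and it raised the question of how the conjecture can be recovered; see the discussion in~\cite{RSZ}. One answer, conjectured in~\cite{PPPR} and proved by Levine~\cite{Levine}, changes the initial state by sending its height to $-\infty$. Our results give an answer in which the initial state is arbitrary and the topplings are perturbed instead. Indeed, when mass is measured in units of $k$, a stochastic toppling sends $\frac1{2d}+O(k^{-1/2})$ to each neighbour. For large $k$ the model is thus a weakly noisy version of the deterministic sandpile with continuous heights~\cite{Gabrielov}.

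For the stochastic sandpile with $k=2$ on $\Z$, Rolla and Sidoravicius~\cite{RS} proved $\frac14\le\zeta_c\le1$, Podder and Rolla~\cite{PR} proved $\zeta_c\ge\frac12$, and Hoffman, Hu, Richey and Rizzolo~\cite{HHRR} proved $\zeta_c<1$. In all dimensions, $\zeta_c>0$ is due to Sidoravicius and Teixeira~\cite{ST} and $\zeta_c<1$ to Campailla, Forien and Taggi~\cite{CFT}. An exact value is available on the complete graph, where the stationary density tends to $\frac12$~\cite{CF}. For the related model of activated random walks, the critical density is the same for all ergodic active initial states~\cite{RSZ}. On $\Z$ that model satisfies the density conjecture~\cite{HJJ}, and above criticality a single active particle can start an infinite avalanche~\cite{BHS,Explosive}.

\subsection{Description of the model and main results}\label{model}

Fix $d\ge1$ and $k\ge2$. A \emph{configuration} is a function $\eta\colon\Z^d\to\N_0$, and a site $x$ is \emph{unstable} if $\eta(x)\ge k$. The sites carry independent Poisson clocks of rate $1$. When the clock of an unstable site rings, the site loses $k$ particles, each of which moves to a uniformly chosen neighbour, independently of everything else. The system \emph{locally fixates} if the number of particles at each site is eventually constant, and it \emph{stays active} otherwise. An initial distribution $\nu$ is called \emph{ergodic} if it is invariant and ergodic under translations, and its \emph{density} is the mean of $\eta(0)$. Put
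\begin{equation}\label{zeta_star}
\zeta_*=\frac{\zeta_s+\frac12}{2d}=\frac12+\frac{\xi_d}{4d}.
\end{equation}
Since $\zeta_s\le2d-1$, we have $\frac12\le\zeta_*<1$.

\begin{theorem}\label{main}
For every $d\ge1$ and $\varepsilon>0$ there is $k_0$ such that the following holds for all $k\ge k_0$ and every ergodic initial distribution $\nu$ with density $\zeta$.
\begin{enumerate}[(i)]
\item If $\zeta\le(\zeta_*-\varepsilon)k$, then the system locally fixates almost surely.
\item If $\zeta\ge(\zeta_*+\varepsilon)k$ and $\nu(\eta(0)\ge k)>0$, then the system stays active almost surely.
\end{enumerate}
In particular, the critical density for i.i.d.\ Poisson initial states satisfies $\zeta_c(k)/k\to\zeta_*$ as $k\to\infty$.
\end{theorem}

The second hypothesis in (ii) only excludes initial states in which nothing ever topples. Unstable sites may be arbitrarily rare, since $k_0$ does not depend on $\nu$.

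One step of the driven-dissipative chain on $\Lambda_n=\{1,\dots,n\}^d$ adds a particle at a uniform site and then topples unstable sites until none is left. Particles that leave $\Lambda_n$ are discarded. Let $\pi_{n,k}$ be a stationary distribution of this chain.

\begin{theorem}\label{driven}
For every $d\ge1$ and $\varepsilon>0$ there is $k_0$ such that, for each $k\ge k_0$, there is $c>0$ with
\[
\pi_{n,k}\Big(\Big|\frac{1}{kn^d}\sum_{x\in\Lambda_n}\eta(x)-\zeta_*\Big|>\varepsilon\Big)\le2e^{-cn^d}\quad\text{for all large } n.
\]
\end{theorem}

In both theorems the volume tends to infinity before $k$ does. They show that the critical and stationary densities agree to leading order in $k$. We make no claim about equality at a fixed $k$.

\subsection{About the proof method}\label{method}

Stabilize an arbitrary configuration in a large set $V$, and suppose that most sites topple many times. Let $P_V$ be the transition matrix of simple random walk killed on leaving $V$. We show that, up to a small exponential factor, no final configuration has probability larger than
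\[
\frac{1}{k^{|V|}\det(I-P_V)} .
\]
The determinant bounds the expected number of ways to reach that configuration when particles may be moved one at a time. This is a form of the cycle popping of Wilson~\cite{Wilson}. The factor $k^{-|V|}$ appears because in the actual dynamics the number of jumps out of each site is a multiple of $k$, and all residues turn out to be about equally likely.

For $k=2$ on the line, Podder and Rolla~\cite{PR} obtained their bound by showing that the parities of the visit counts of many particles are close to independent fair bits. We need a statement of this kind modulo $k$ and in all dimensions. We obtain it by inserting round trips along edges, an operation used in~\cite{CFT} to change the parity of the odometer.

On the other hand, the final configuration passes a version of Dhar's burning test~\cite{Dhar90} built from the last toppling at each site; for burning tests with random topplings see also~\cite{CMS}. When $k$ is large, the configurations that pass are close to recurrent configurations of the deterministic sandpile, and there are about $k^{|V|}\det(I-P_V)$ of them. This number cancels the bound above. Hence a density that is exponentially unlikely among recurrent configurations is exponentially unlikely for the stochastic sandpile too.

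Fixation at densities below $\zeta_*k$ then follows from conservation of mass. Above $\zeta_*k$, a ball in which most sites topple many times must expel its surplus. This makes most sites of a slightly larger ball topple many times, and the argument can be repeated indefinitely.

\section{Site-wise representation}\label{sitewise}

To each site $x$ we attach a stack of \emph{instructions} $J_{x,1},J_{x,2},\dots$, each a uniformly chosen neighbour of $x$. They are independent of each other and of the initial configuration. The $j$-th toppling of $x$ moves $k$ particles from $x$ to the sites $J_{x,i}$ with $k(j-1)<i\le kj$. A toppling is \emph{legal} if the site is unstable just before it. The next two lemmas are standard, see~\cite{RS} for $k=2$. We include the short proofs for general $k$.

Let $V\subset\Z^d$ be finite. We call $v\colon V\to\N_0\cup\{\infty\}$ \emph{stabilizing} for $\eta$ if, at every $x\in V$ with $v(x)<\infty$,
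\[
\eta(x)+\sum_{y\in V}\#\{i\le kv(y):J_{y,i}=x\}-kv(x)<k.
\]

\begin{lemma}\label{least_action}
If $v$ is stabilizing for $\eta$, then a legal sequence of topplings in $V$ topples each $x\in V$ at most $v(x)$ times.
\end{lemma}

\begin{proof}
Consider the first toppling that exceeds $v$, and let $x$ be its site. Just before it, $x$ has toppled $v(x)$ times and every other $y$ at most $v(y)$ times. So $x$ holds fewer than $k$ particles, and the toppling is not legal.
\end{proof}

Legal topplings in $V$ almost surely come to an end, because from any unstable state a bounded number of them expels a particle with probability bounded away from zero. By Lemma~\ref{least_action}, the number $u_V(x)$ of topplings at $x$ and the final configuration $\sigma_V\in\{0,\dots,k-1\}^V$ do not depend on the order of the topplings. Moreover, the \emph{odometer} $u_V$ is non-decreasing in $V$ and in $\eta$. We write $u=\sup_V u_V$.

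\begin{lemma}\label{zero_one}
For an ergodic initial distribution,
\[
\Prob[\text{the system locally fixates}]=\Prob[u(0)<\infty]\in\{0,1\}.
\]
\end{lemma}

\begin{proof}
Construct the process from the clocks and the stacks, and let $h(x)$ be the total number of topplings at $x$. Each toppling depends on finitely many earlier ones, so it ends a finite legal sequence, and $h\le u$. If $h(x)<\infty$, then $x$ is eventually stable, as its clock rings infinitely often. Hence $h$ is stabilizing in every finite $V$, and $u\le h$. Thus local fixation means that $u$ is finite everywhere. If $u(x)=\infty$, then almost surely each neighbour of $x$ receives infinitely many particles, so $u$ is infinite everywhere. This event is translation invariant, and the product of an ergodic law with an i.i.d.\ law is ergodic.
\end{proof}

\section{Flat configurations and the phase transition}\label{flat}

An \emph{$m$-cube} is a set of the form $mz+\{0,\dots,m-1\}^d$ with $z\in\Z^d$. Given $\varepsilon>0$, a cube is \emph{typical} for a configuration $\sigma$ if the average of $\sigma$ on it differs from $\zeta_*k$ by less than $\varepsilon k$. Given also $\beta>0$ and $m$, we call $\sigma$ \emph{flat} in $V$ if all but at most $\beta|V|$ sites of $V$ belong to typical $m$-cubes contained in $V$. Let $\partial_mV$ be the set of sites of $V$ within $\ell^\infty$-distance $m$ of $\Z^d\setminus V$.

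Both theorems rest on the following lemma, whose proof occupies \S\ref{estimate}.

\begin{lemma}\label{main_lemma}
Given $\varepsilon,\beta\in(0,1)$, there are $m$ and $k_0$ with the following property. For each $k\ge k_0$ there are $\delta,c>0$ and $K\in\N$ such that, for every finite $V$ with $|\partial_mV|\le\delta|V|$ and every initial configuration $\eta$,
\begin{equation}\label{main_bound}
\Prob\big[\#\{x\in V:u_V(x)\le K\}\le\delta|V| \text{ and } \sigma_V \text{ is not flat}\big]\le2e^{-c|V|}.
\end{equation}
\end{lemma}

The condition on $V$ holds for all large boxes $\Lambda_n$ and all large Euclidean balls $B_R=\{x\in\Z^d:|x|<R\}$. We abbreviate $u_{B_R}$ and $\sigma_{B_R}$ to $u_R$ and $\sigma_R$. In proving the theorems we may assume that $\varepsilon\le\frac13$.

\subsection{Flatness implies fixation}\label{fixation}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Apply Lemma~\ref{main_lemma} with both parameters equal to $\varepsilon/3$, and let $k\ge k_0$. Suppose that the system does not fixate almost surely. By Lemma~\ref{zero_one}, $\Prob[u_r(0)\le K]\to0$ as $r\to\infty$. Monotonicity and translation invariance give $\Prob[u_R(x)\le K]\le\Prob[u_r(0)\le K]$ for $x\in B_{R-r}$. So the expected fraction of sites of $B_R$ with $u_R\le K$ tends to $0$. By Markov's inequality and \eqref{main_bound}, the probability that $\sigma_R$ is flat tends to $1$.

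A flat configuration has at least $(1-\frac\varepsilon3)(\zeta_*-\frac\varepsilon3)k|B_R|$ particles. The expected number of particles in $\sigma_R$ is at most $\zeta|B_R|$. Hence $\zeta\ge(\zeta_*-\frac{2\varepsilon}3)k$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{driven}]
Apply Lemma~\ref{main_lemma} with both parameters equal to $\varepsilon/2$. The average of a flat configuration is then within $\varepsilon k$ of $\zeta_*k$. Start the chain from $\pi_{n,k}$ and run it for $t$ steps. Since the order of topplings is irrelevant, we may add all $t$ particles first and stabilize afterwards. As $t\to\infty$, with probability tending to $1$ every site receives at least $(K+1)k$ added particles, and so topples more than $K$ times. The final state has law $\pi_{n,k}$, and \eqref{main_bound} completes the proof.
\end{proof}

\subsection{The odometer and the Green function}\label{green}

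Let $G_R(x,y)$ be the Green function of simple random walk killed on leaving $B_R$. It is symmetric, and it vanishes unless $x,y\in B_R$. For an edge $e$ of $\Z^d$, given an arbitrary orientation, $\nabla_e$ denotes the increment of a function along $e$. In this subsection $C$ denotes constants that depend only on $d$.

\begin{lemma}\label{green_lemma}
There is $C_0=C_0(d)$ such that the following holds. Let $R\ge2$ and $|y|\le R-1$, and write $g=G_R(\cdot,y)$ and $r=R-|y|$. Then
\begin{gather}
\sum_x g(x)\ge rR,\qquad \sum_{x\in A}g(x)\le C_0\,r|A|^{1/d}\quad\text{for all }A\subseteq B_R,\label{green_mass}\\
\sum_e|\nabla_eg|^2\le CR,\qquad \sum_e|\nabla_eg|\le CR^{2-\frac1{2d}}.\label{green_grad}
\end{gather}
\end{lemma}

\begin{proof}
Let $(X_t)$ be the walk started at $y$, and $T$ its exit time from $B_R$. Since $|X_t|^2-t$ is a martingale,
\begin{equation}\label{exit_time}
R^2-|y|^2\le\sum_xG_R(x,y)=\Ex T\le(R+1)^2 .
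\end{equation}
This holds for every $y\in B_R$ and gives the first bound.

For $d=1$ the second bound follows from $g\le g(y)\le Cr$. Let $d\ge2$ and $A\neq\emptyset$. The walk has left $B_R$ once it has advanced by $r$ in the direction of $y$ (in any fixed direction if $y=0$). The gambler's ruin estimate~\cite[\S5.1]{LL} therefore gives $\Prob[T>t]\le Crt^{-1/2}$ for $t\ge1$. By the Markov property at time $\lfloor t/2\rfloor$ and the bound $Ct^{-d/2}$ on $t$-step transition probabilities,
\[
\Prob[X_t\in A,\ T>t]\le Cr|A|\,t^{-(d+1)/2}\quad\text{for }t\ge2.
\]
We sum the former estimate over $t\le|A|^{2/d}$ and the latter over $t>|A|^{2/d}$ to get \eqref{green_mass}.

Summation by parts gives $\sum_e\nabla_eg\,\nabla_e\varphi=2d\,\varphi(y)$ for every $\varphi$ vanishing outside $B_R$. Taking $\varphi=g$, and using \eqref{green_mass} with $A=\{y\}$, proves the first part of \eqref{green_grad}. Now take $\varphi=\min\{g,s\}$ with $s=R^{3-d}$. Then $\sum_e|\nabla_e\varphi|^2\le\sum_e\nabla_eg\,\nabla_e\varphi\le2ds$, so $\sum_e|\nabla_e\varphi|\le CR^{3/2}$ by the Cauchy--Schwarz inequality. By \eqref{exit_time}, the set $A=\{g>s\}$ has at most $CR^{d-1}$ sites. Hence
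\[
\sum_e|\nabla_e(g-\varphi)|\le2d\sum_{x\in A}g(x)\le CR^{2-1/d}.
\]
Adding the last two bounds finishes the proof.
\end{proof}

For a function $\varphi$ on $B_R$, let $\varphi^{[n]}$ be obtained by replacing $\varphi$ with its average on each $n$-cube contained in $B_R$. The oscillation of $g$ on a cube is at most the sum of $|\nabla_eg|$ over the edges of that cube. So \eqref{green_grad} gives, for $|y|\le R-1$,
\begin{equation}\label{averaging}
\Big|\sum_xG_R(x,y)\big(\varphi(x)-\varphi^{[n]}(x)\big)\Big|\le Cn^d\,\|\varphi\|_\infty\,R^{2-\frac1{2d}}.
\end{equation}

\begin{lemma}\label{martingale}
Let $R\ge2$ and $|y|\le R-1$, and let $\eta$ be a deterministic configuration bounded by $M$. Then
\begin{equation}\label{representation}
k\,u_R(y)=\sum_xG_R(x,y)\big(\eta(x)-\sigma_R(x)\big)+\mathcal M_R(y),
\end{equation}
where $\Ex[\mathcal M_R(y)^2]\le CMR^3$.
\end{lemma}

\begin{proof}
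Write $g=G_R(\cdot,y)$, and let $Pg(x)$ be the average of $g$ over the neighbours of $x$. On $B_R$ we have $g-Pg=\1_{\{y\}}$. Thus a jump from $x\in B_R$ to $z$ changes the sum of $g$ over all particles by $(g(z)-Pg(x))-\1_{x=y}$. This gives \eqref{representation} with
\[
\mathcal M_R(y)=\sum_{x\in B_R}\ \sum_{i\le ku_R(x)}\big(g(J_{x,i})-Pg(x)\big).
\]
Stabilize by always toppling the first unstable site in some fixed order. The corresponding sum over the first $n$ topplings is a martingale in $n$, started at $0$. The identity \eqref{representation} holds after $n$ topplings, with the current odometer and configuration, and for every $y\in B_R$. Taking expectations, using \eqref{exit_time} and letting $n\to\infty$, we get $\Ex[ku_R(x)]\le M(R+1)^2$ for all $x\in B_R$. By orthogonality of the increments and Fatou's lemma,
\[
\Ex[\mathcal M_R(y)^2]\le\sum_{x\in B_R}\Ex[ku_R(x)]\,\frac1{2d}\sum_{z\sim x}\big(g(z)-g(x)\big)^2\le CMR^3,
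\]
where the last step uses \eqref{green_grad}.
\end{proof}

\subsection{Growth of an active region}\label{growth}

Fix $\varepsilon\le\frac13$ and choose $\beta\in(0,1)$ with $6C_0(2\beta)^{1/d}\le\varepsilon$. Take $m$ and $k_0$ from Lemma~\ref{main_lemma}, fix $k\ge k_0$, and take the corresponding $\delta$, $c$ and $K$. These choices remain in force until the end of \S\ref{activity}.

We call $\eta$ \emph{$n$-dense} in $B_R$ if all but at most $\beta|B_R|$ sites of $B_R$ belong to $n$-cubes contained in $B_R$ on which the average of $\eta$ is at least $(\zeta_*+4\varepsilon)k$.

\begin{lemma}\label{growth_lemma}
For all $M,n\in\N$ there is $R_*$ with the following property. Let $R_0\ge R_*$. Suppose that the deterministic configuration $\eta$ is bounded by $M$, satisfies $\eta\ge2k$ on $B_{R_0}$, and is $n$-dense in $B_R$ for every $R\ge R_0$. Then $\Prob[u(0)=\infty]\ge\frac12$.
\end{lemma}

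\begin{proof}
Throughout the proof $R\ge R_0$, and $R_*$ is taken large in terms of $M$, $n$ and the constants fixed above. Choose $\gamma\in(0,1)$ with $1-(1-\gamma)^d<\delta/4$, so that
\begin{equation}\label{shell}
|B_R\setminus B_{(1-\gamma)R}|\le\tfrac\delta4|B_R|.
\end{equation}
Call $R$ \emph{favourable} if
\[
\sum_xG_R(x,y)\big(\eta(x)-\sigma_R(x)\big)\ge\varepsilon\gamma kR^2\quad\text{for all }y\in B_{(1-\gamma)R}.
\]
The radius $R_0$ is favourable by \eqref{green_mass}, because $\eta-\sigma_{R_0}\ge k$ on $B_{R_0}$.

We claim that $R$ is favourable whenever $\sigma_R$ is flat. In that case $\varphi=\eta^{[n]}-\sigma_R^{[m]}$ is at least $3\varepsilon k$ outside a set $A\subseteq B_R$ with $|A|\le2\beta|B_R|\le2\beta(3R)^d$, and at least $-k$ on $A$. Hence $\varphi\ge3\varepsilon k-2k\1_A$. With $r=R-|y|\ge\gamma R$, the bounds \eqref{green_mass} and the choice of $\beta$ give
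\[
\sum_xG_R(x,y)\varphi(x)\ge3\varepsilon krR-6C_0(2\beta)^{1/d}krR\ge2\varepsilon\gamma kR^2.
\]
By \eqref{averaging}, replacing $\varphi$ with $\eta-\sigma_R$ changes the left side by at most $\varepsilon\gamma kR^2$. This proves the claim.

Call $R$ \emph{quiet} if $|\mathcal M_R(y)|\le\frac12\varepsilon\gamma kR^2$ for $y=0$ and for all but at most $\frac\delta4|B_R|$ sites $y\in B_{(1-\gamma)R}$. By Lemma~\ref{martingale} and Markov's inequality, $R$ fails to be quiet with probability at most $C'/R$, where $C'$ does not depend on $R$ or $\eta$. If $R$ is favourable and quiet, then \eqref{representation} and \eqref{shell} show that
\begin{equation}\label{large_odometer}
u_R\ge\tfrac12\varepsilon\gamma R^2>K\quad\text{at $0$ and at all but at most $\tfrac\delta2|B_R|$ sites of $B_R$.}
\end{equation}

Let $R_j=(1-\gamma)^{-j}R_0$. With probability at least
\[
1-\sum_{j\ge0}\Big(\frac{C'}{R_j}+2e^{-c|B_{R_j}|}\Big)\ge\frac12,
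\]
every $R_j$ is quiet and the event in \eqref{main_bound} occurs for none of the balls $B_{R_j}$. When this happens, every $R_j$ is favourable, by induction. Indeed, if $R_j$ is favourable, then \eqref{large_odometer} holds for $R_j$. By monotonicity and \eqref{shell}, at most $\frac{3\delta}4|B_{R_{j+1}}|$ sites of $B_{R_{j+1}}$ have $u_{R_{j+1}}\le K$. So $\sigma_{R_{j+1}}$ is flat and $R_{j+1}$ is favourable. Thus \eqref{large_odometer} holds for all $R_j$, and $u(0)=\infty$.
\end{proof}

\subsection{Growth implies activity}\label{activity}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
As $\varepsilon$ is arbitrary, we may assume that $\zeta\ge(\zeta_*+6\varepsilon)k$. Choose $M\ge k$ such that $\min\{\eta,M\}$ has density greater than $(\zeta_*+5\varepsilon)k$. By monotonicity we may replace $\eta$ with this truncation. It is still ergodic, and almost surely it has infinitely many unstable sites.

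Call an $n$-cube \emph{light} if the average of $\eta$ on it is less than $(\zeta_*+4\varepsilon)k$. By the ergodic theorem we can fix $n$ such that a cube is light with probability at most $\beta/8$. By the ergodic theorem for the subgroup $n\Z^d$, the fraction of light cubes among those contained in $B_R$ converges almost surely, to a limit whose mean is at most $\beta/8$. This limit is at most $\beta/4$ with probability at least $\frac12$.

Let $R_*$ be given by Lemma~\ref{growth_lemma} for $M+2k$ and $n$. It follows that for some $R_0\ge R_*$ the following event has positive probability: for all $R\ge R_0$, all but at most $\frac\beta2|B_R|$ sites of $B_R$ belong to $n$-cubes that are contained in $B_R$ and are not light. Fix a configuration $\eta$ in this event with infinitely many unstable sites.

Choose $R_1\ge R_0$ with $2n^d|B_{R_0}|\le\frac\beta2|B_{R_1}|$, and pick $2|B_{R_0}|$ unstable sites outside $B_{R_1}$. When an unstable site topples, with positive probability all $k$ particles go to a prescribed neighbour, which is then unstable. In this way $k$ particles can be carried along any finite path by legal topplings, with no other change to the configuration. So, with positive probability, a fixed legal sequence takes $k$ particles from each picked site and delivers $2k$ particles to each site of $B_{R_0}$.

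The resulting configuration is bounded by $M+2k$ and is at least $2k$ on $B_{R_0}$. No site of $B_{R_1}$ has lost particles, and at most $2|B_{R_0}|$ cubes have, so it is $n$-dense in $B_R$ for all $R\ge R_0$. The unused instructions are still independent and uniform, and Lemma~\ref{growth_lemma} applies to them. Hence $\Prob[u(0)=\infty]>0$, and the system stays active almost surely by Lemma~\ref{zero_one}.
\end{proof}

\section{High probability of flatness}\label{estimate}

Fix a finite set $V$ and write $N=|V|$. A \emph{flow} $f$ assigns a number $f(x,y)\in\N_0$ to each $x\in V$ and each neighbour $y$ of $x$ in $\Z^d$. For $x\in V$ we set
\[
|f|(x)=\sum_{y\sim x}f(x,y),\qquad \dv f(x)=|f|(x)-\sum_{y\in V,\ y\sim x}f(y,x).
\]
The \emph{weight} of $f$ is
\[
W(f)=\prod_{x\in V}\frac{|f|(x)!}{\prod_{y\sim x}f(x,y)!}\,(2d)^{-|f|(x)} .
\]
This is the probability that, for all $x$ and $y$, exactly $f(x,y)$ of the first $|f|(x)$ instructions at $x$ point to $y$. We call $f$ \emph{balanced} at $x$ if
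\begin{equation}\label{balanced}
2d\big(f(x,y)+k\big)\le(1+k^{-2})\,|f|(x)\quad\text{for all }y\sim x.
\end{equation}

Let $p_t$ be the probability that simple random walk is at its starting point at time $t$, and put $\kappa=\sum_{t\ge1}p_t/t<\infty$. Since $\operatorname{tr}P_V^t\le Np_t$,
\begin{equation}\label{determinant}
\frac1{\det(I-P_V)}=\exp\Big(\sum_{t\ge1}\frac{\operatorname{tr}P_V^t}{t}\Big)\le e^{\kappa N}.
\end{equation}
For an $m$-cube $Q$ write $D_m=\det(I-P_Q)$. For each $t$ we have $m^{-d}\operatorname{tr}P_Q^t\to p_t$, so dominated convergence gives
\begin{equation}\label{cube_det}
m^{-d}\log D_m\to-\kappa\quad\text{as }m\to\infty.
\end{equation}

The proof of Lemma~\ref{main_lemma} uses two further lemmas. The first bounds the probability of any given outcome. For $U\subseteq V$, let $U^+=\{x\in U:x+e_1\in U\}$.

\begin{lemma}\label{residues}
Let $U\subseteq V$ and $\psi\in\Z^V$. Let $\mathcal F$ be the set of flows $f$ that are balanced at every site of $U$ and satisfy $\dv f=\psi$ and $|f|(x)\equiv0\bmod k$ for all $x\in V$. Then
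\[
\sum_{f\in\mathcal F}W(f)\le k^{-|U^+|}\,e^{(\kappa+2/k)N}.
\]
\end{lemma}

The second counts the possible outcomes. Given a configuration $\sigma$ and a flow $\tau$, we say that $(\sigma,\tau)$ \emph{burns} a set $Q$ if every non-empty $A\subseteq Q$ contains a site $x$ with
\begin{equation}\label{burn}
\sigma(x)\ge\sum_{y\in A,\ y\sim x}\tau(y,x).
\end{equation}

\begin{lemma}\label{cube_lemma}
Given $\varepsilon>0$, there is $c_0>0$ such that the following holds for all large $m$ and all $k$ large enough in terms of $m$. Let $Q$ be an $m$-cube and let $\sigma$ be uniform on $\{0,\dots,k-1\}^Q$. Independently, let $\tau$ be the flow of one random toppling at each site of $Q$. Then
\[
\Ex\Big[\1_{\{(\sigma,\tau)\text{ burns }Q\}}\exp\big(c_0m^d\,\1_{\{Q\text{ is not typical for }\sigma\}}\big)\Big]\le3D_m .
\]
\end{lemma}

Lemma~\ref{residues} is proved in \S\S\ref{flows}--\ref{modk} and Lemma~\ref{cube_lemma} in \S\S\ref{recurrent}--\ref{cube}. We first show that they imply Lemma~\ref{main_lemma}.

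\begin{proof}[Proof of Lemma~\ref{main_lemma}]
Let $\alpha=c_0\beta/10$. By \eqref{cube_det} we can fix $m$, large enough for Lemma~\ref{cube_lemma}, with $3D_m\le e^{(\alpha-\kappa)m^d}$. Take $k_0\ge2/\alpha$ large enough for Lemma~\ref{cube_lemma}, and let $k\ge k_0$. Choose $\delta>0$ so small that
\[
5\delta\log k+3\delta\kappa m^d\le\alpha,\qquad 3\delta m^d\le\frac\beta2,\qquad \sum_{j\le2\delta N}\binom Nj\le e^{\alpha N}\ \text{ for all }N.
\]

Call $x$ \emph{regular} if, for every $j\ge K$, the flow given by the first $kj$ instructions at $x$ is balanced at $x$. By the strong law of large numbers we can choose $K$ such that a site is regular with probability at least $1-\delta/2$. These events are independent. By Hoeffding's inequality, $V$ has more than $\delta N$ irregular sites with probability at most $e^{-\delta^2N/2}$.

Let $\mathcal U$ be the set of $x\in V$ such that $u_V(x)\ge1$ and the flow given by the first $u_V(x)-1$ topplings of $x$ is balanced at $x$. It contains every regular site with $u_V(x)>K$. It therefore suffices to prove that
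\begin{equation}\label{goal}
\Prob\big[|V\setminus\mathcal U|\le2\delta N\text{ and }\sigma_V\text{ is not flat}\big]\le e^{-\alpha N}.
\end{equation}

Fix $U\subseteq V$ with $|V\setminus U|\le2\delta N$, and let $\mathcal Q$ be the family of $m$-cubes contained in $U$. Using $|\partial_mV|\le\delta N$, we have
\begin{equation}\label{sizes}
|U^+|\ge(1-5\delta)N\qquad\text{and}\qquad(1-3\delta m^d)N\le m^d|\mathcal Q|\le N.
\end{equation}
Let $Z(\sigma)$ be the number of cubes in $\mathcal Q$ that are not typical for $\sigma$. If $\sigma$ is not flat, then $m^dZ(\sigma)\ge\beta N/2$.

On the event $\{\mathcal U=U\}$, let $\tau_V$ be the flow formed by the last toppling of each site of $U$. Then $(\sigma_V,\tau_V)$ burns $U$, and hence every cube of $\mathcal Q$. To see this, fix a legal stabilizing sequence, and given $A\subseteq U$ let $x$ be the site of $A$ whose last toppling comes first. The particles sent to $x$ by the last topplings of the other sites of $A$ never leave $x$, which gives \eqref{burn}.

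Now fix possible values $\sigma$ and $\tau$ of $\sigma_V$ and $\tau_V$. If they occur together with $\{\mathcal U=U\}$, then the flow $f$ of all the remaining topplings belongs to the set $\mathcal F$ of Lemma~\ref{residues}, with $\psi=\eta-\sigma-\dv\tau$. Moreover, the first $|f|(x)$ instructions at each $x$ give $f(x,\cdot)$, and for $x\in U$ the next $k$ instructions give $\tau(x,\cdot)$. For a fixed $f$ this has probability $W(f)W(\tau)$. By a union bound over $f$,
\begin{equation}\label{pointwise}
\Prob[\mathcal U=U,\ \sigma_V=\sigma,\ \tau_V=\tau]\le k^{-|U^+|}\,e^{(\kappa+\alpha)N}\,W(\tau).
\end{equation}

Multiply \eqref{pointwise} by $e^{c_0m^dZ(\sigma)}$ and sum over the pairs $(\sigma,\tau)$ that burn every cube of $\mathcal Q$. The weights $k^{-N}W(\tau)$ form the joint law of a uniform $\sigma\in\{0,\dots,k-1\}^V$ and independent topplings at the sites of $U$. Under this law different cubes are independent. So Lemma~\ref{cube_lemma} and \eqref{sizes} give
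\begin{align*}
\Ex\big[e^{c_0m^dZ(\sigma_V)}\,\1_{\{\mathcal U=U\}}\big]
&\le k^{N-|U^+|}\,e^{(\kappa+\alpha)N}\,(3D_m)^{|\mathcal Q|}\\
&\le\exp\big((5\delta\log k+2\alpha+3\delta\kappa m^d)N\big)\le e^{3\alpha N}.
\end{align*}
Since $c_0\beta/2=5\alpha$, Markov's inequality bounds the probability that $\mathcal U=U$ and $\sigma_V$ is not flat by $e^{-2\alpha N}$. There are at most $e^{\alpha N}$ choices of $U$, and \eqref{goal} follows.
\end{proof}

\subsection{Flows with a given divergence}\label{flows}

We first drop the condition on residues.

\begin{lemma}\label{popping}
For every $\psi\in\Z^V$,
\[
\sum_{f:\ \dv f=\psi}W(f)\le\frac1{\det(I-P_V)} .
\]
\end{lemma}

\begin{proof}
For $v\in\N_0^V$, let $f_v$ be the flow given by the first $v(x)$ instructions at each $x\in V$. Call $v$ a \emph{solution} if $\dv f_v=\psi$. The sum in the statement is the expected number of solutions.

If $v$ and $v'$ are solutions, then so is $v''=\min\{v,v'\}$. Indeed, let $x\in V$, and say $v(x)\le v'(x)$. Then $f_{v''}$ has the same outflow from $x$ as $f_v$, and no larger inflow. Thus $\dv f_{v''}\ge\psi$. On the other hand, $\sum_x\dv f_{v''}(x)$ is the number of jumps of $f_{v''}$ that leave $V$, so it is at most $\sum_x\dv f_v(x)=\sum_x\psi(x)$. Hence $\dv f_{v''}=\psi$.

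Consequently, if there is a solution, there is a least one. The event that a given $v$ is the least solution says that $v$ is a solution and no smaller vector is. It depends only on the first $v(x)$ instructions at each $x$. On this event, the solutions are the vectors $v+h$ with $h\in\N_0^V$ such that the next $h(x)$ instructions at each $x$ form a flow of zero divergence. Those instructions are independent of the event. Summing over $v$, we find
\[
\sum_{\dv f=\psi}W(f)=\Prob[\text{a solution exists}]\sum_{\dv f=0}W(f).
\]

A flow of zero divergence has no jumps leaving $V$. The total weight of such flows with $|f|=h$ is therefore the coefficient of $\prod_xz_x^{h(x)}$ in $\prod_x\big(\sum_{y}P_V(x,y)z_y\big)^{h(x)}$. By MacMahon's master theorem (see~\cite{CartierFoata}), the sum over $h$ of these coefficients, weighted by $s^{\sum_xh(x)}$, is the power series of $1/\det(I-sP_V)$. This series converges at $s=1$, because the spectral radius of $P_V$ is less than $1$.
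\end{proof}

\subsection{Residues of the number of jumps}\label{modk}

\begin{proof}[Proof of Lemma~\ref{residues}]
Let $f\in\mathcal F$ and $j\in\{0,\dots,k-1\}^{U^+}$. Define the flow $f^j$ by adding to $f$, for each $x\in U^+$, exactly $j_x$ jumps from $x$ to $x+e_1$ and $j_x$ jumps from $x+e_1$ to $x$. Then $\dv f^j=\psi$. Setting $j_x=0$ for $x\notin U^+$, we also have
\[
|f^j|(x)\equiv j_x+j_{x-e_1}\bmod k\quad\text{for all }x\in V.
\]
These congruences determine $j$, one site at a time, along each line parallel to $e_1$. So the map $(f,j)\mapsto f^j$ is injective.

Adding one jump from $x$ to $y$ to a flow $f'$ multiplies its weight by
\[
\frac{|f'|(x)+1}{2d\,(f'(x,y)+1)} .
\]
In passing from $f$ to $f^j$ we add fewer than $k$ jumps along each directed edge, all starting in $U$. By \eqref{balanced}, each of these factors is at least
\[
\frac{|f|(x)}{2d\,(f(x,y)+k)}\ge\frac1{1+k^{-2}} .
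\]
At most $2kN$ jumps are added, so $W(f^j)\ge e^{-2N/k}W(f)$. Summing over $f$ and $j$, and then using Lemma~\ref{popping} and \eqref{determinant}, we obtain
\[
k^{|U^+|}e^{-2N/k}\sum_{f\in\mathcal F}W(f)\le\sum_{f':\ \dv f'=\psi}W(f')\le e^{\kappa N}.\qedhere
\]
\end{proof}

\subsection{The density of a recurrent configuration}\label{recurrent}

Let $Q$ be an $m$-cube. A configuration $H\in\{0,\dots,2d-1\}^Q$ of the deterministic sandpile is \emph{recurrent} if every non-empty $A\subseteq Q$ contains a site $x$ such that $H(x)$ is at least the number of neighbours of $x$ in $A$. Let $\Gamma$ be the multigraph obtained from $\Z^d$ by merging all sites outside $Q$ into one vertex and deleting loops. Given an ordering of the edges of $\Gamma$ and a spanning tree $\mathcal T$, an edge $e\notin\mathcal T$ is \emph{externally active} if it is the smallest edge of the cycle in $\mathcal T\cup\{e\}$.

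We use four known facts, in which $H$ is a uniform recurrent configuration and $\mathcal T$ is a uniform spanning tree of $\Gamma$.
\begin{enumerate}[(a)]
\item There are $(2d)^{m^d}D_m$ recurrent configurations~\cite{Dhar90,MD}.
\item As $m\to\infty$, the mean of $m^{-d}\sum_xH(x)$ tends to $\zeta_s$; see~\cite{LP} and \eqref{zeta_s}.
\item For every ordering of the edges, $\sum_xH(x)$ has the same law as the number of externally active edges of $\mathcal T$ plus a constant that depends only on $\Gamma$~\cite{Merino}.
\item If a function $F$ of edge sets changes by at most $L$ when one edge is added or removed, then $\Prob[|F(\mathcal T)-\Ex F(\mathcal T)|\ge t]\le2\exp(-t^2/(8L^2m^d))$~\cite{PP}.
\end{enumerate}

\begin{lemma}\label{concentration}
For every $a>0$ there is $c_1>0$ such that, for all large $m$,
\[
\Prob\Big[\Big|m^{-d}\sum_{x\in Q}H(x)-\zeta_s\Big|\ge a\Big]\le e^{-c_1m^d}.
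\]
\end{lemma}

\begin{proof}
Order the edges by i.i.d.\ uniform labels, independent of $\mathcal T$, and let $S$ be the number of externally active edges. By (b) and (c), it suffices to show that $\Prob[|S-\Ex S|\ge\frac a2m^d]$ is exponentially small in $m^d$.

Fix an integer $\ell\ge10d/a$. Call an edge \emph{interior} if its endpoints are at distance more than $\ell$ from $\Z^d\setminus Q$. Let $X$ count the interior edges $e\notin\mathcal T$ for which $\mathcal T\cup\{e\}$ contains a cycle of length at most $\ell$ whose smallest edge is $e$. Let $Y$ count the interior edges $e\notin\mathcal T$ whose cycle has length more than $\ell$ and which are smaller than the next $\ell-1$ edges of that cycle, read from a fixed endpoint of $e$. Then
\[
X\le S\le X+Y+O(\ell m^{d-1}).
\]

Whether $e$ contributes to $X$ depends only on the tree and the labels within distance $\ell$ of $e$. So changing one edge or one label changes $X$ by at most a constant $L=L(\ell,d)$. We apply (d) to $X$ conditionally on the labels, and the bounded differences inequality to the conditional mean of $X$ given the labels. This shows that $|X-\Ex X|\le\frac a{10}m^d$ except with exponentially small probability.

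Given $\mathcal T$, the mean of $Y$ is at most $dm^d/\ell\le\frac a{10}m^d$, and changing one label changes $Y$ by at most a constant depending on $\ell$ and $d$. By the bounded differences inequality, $Y\le\frac a5m^d$ except with exponentially small probability. Outside the two exceptional events,
\[
|S-\Ex S|\le|X-\Ex X|+Y+\Ex Y+O(\ell m^{d-1})<\tfrac a2m^d
\]
for all large $m$.
\end{proof}

\subsection{The burning test on a cube}\label{cube}

\begin{proof}[Proof of Lemma~\ref{cube_lemma}]
Fix $m$ and let $k\to\infty$. The pair $(\sigma/k,\tau/k)$ converges in distribution to $(s,\frac1{2d})$, where $s$ is uniform on $[0,1]^Q$. Write $2d\,s=H+\Theta$, where $H$ is the integer part and $\Theta$ the fractional part. The limiting pair burns $Q$ exactly when $H$ is recurrent, and by (a) this has probability $D_m$. Conditionally on this event, $H$ is a uniform recurrent configuration and $\Theta$ is uniform on $[0,1]^Q$.

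By \eqref{zeta_star}, the average of $s$ can differ from $\zeta_*$ by $\varepsilon$ or more only if the average of $H$ differs from $\zeta_s$, or the average of $\Theta$ differs from $\frac12$, by at least $d\varepsilon$. By Lemma~\ref{concentration} and Hoeffding's inequality, there is $c_0=c_0(\varepsilon,d)>0$ such that this has conditional probability at most $e^{-c_0m^d}$ for all large $m$.

The conditions that $(\sigma,\tau)$ burns $Q$ and that $Q$ is not typical both define closed sets of values of $(\sigma/k,\tau/k)$, and these sets do not depend on $k$. The portmanteau theorem gives
\begin{align*}
\limsup_{k\to\infty}\Prob[(\sigma,\tau)\text{ burns }Q]&\le D_m,\\
\limsup_{k\to\infty}\Prob[(\sigma,\tau)\text{ burns }Q,\ Q\text{ is not typical}]&\le D_m\,e^{-c_0m^d}.
\end{align*}
The upper limit of the expectation in the lemma is thus at most $2D_m$, so the expectation is at most $3D_m$ for all large $k$.
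\end{proof}

\end{document}
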